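# Bosonization and critical exponents in a one-dimensional Bose–Fermi mixture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integrable mixture of bosons and spinless fermions with repulsive $\delta$-interaction. We prove that on a large ring all time-separated ground state correlation functions of the fields are asymptotic to those of a two-component Luttinger liquid. The exponents are given by the dressed charge matrix, and the amplitudes do not vanish. This holds for every coupling constant and all positive densities. The proof obtains the form factors of the fields from one universal rational function, and then controls the whole form factor series.

## 1 Introduction

This paper deals with a gas of bosons and spinless fermions on a ring of length $L$. Its Hamiltonian is

$$H=\int_0^L\Bigl(\partial_x\Psi_i^\dagger\partial_x\Psi_i+\varkappa\,\Psi_i^\dagger\Psi_j^\dagger\Psi_j\Psi_i\Bigr)dx,\qquad \varkappa>0, \tag{1.1}$$

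with summation over $i,j\in\{b,f\}$. The canonical Bose field $\Psi_b$ commutes with the canonical Fermi field $\Psi_f$. Lai and Yang [1] solved the model by the nested Bethe ansatz; see also [2].

The ground state of a nested model has several Fermi seas. One expects its correlation functions to be those of vertex operators of several free bosons, with exponents determined by the dressed charge matrix. This extension of Haldane's hypothesis [3] was formulated in [4, 5] and worked out for (1.1) by Frahm and Palacios [6]. These works read the exponents from the finite-size spectrum, assuming conformal invariance.

A form factor approach to such asymptotics was developed in [7, 8, 9] and extended to nested models by Kozlowski and Ragoucy [10]. It rests on assumptions, notably that the series may be restricted to excitations at the Fermi boundaries and evaluated term by term. Proofs are known for weakly coupled fermions with spin [11], and for the height function of the six-vertex model, which has one Fermi sea [12, 13]. To our knowledge there is no proof for a model with several interacting Fermi seas at arbitrary coupling. We give one for the multi-point functions of the fields in (1.1), in the scaling limit on the ring.

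Our starting point is an idea of Pakuliak, Ragoucy and Slavnov [14], who applied it to the two-component Bose gas. A field is a zero mode, that is, a Bethe parameter sent to infinity. Its form factor is a universal function of the Bethe parameters, so it can be computed in an auxiliary setting where the constraints of the physical model are lifted. We implement this directly on wave functions. Determinant formulas for algebraic $\mathfrak{gl}(2|1)$ Bethe vectors are known [15, 16, 17]. The version derived here, which resembles the one-component formula of [18], has a positivity property that makes the amplitudes non-zero. Its analyticity in the twist lets us bound the contributions of all other states.

Section 2 collects the exact results. In Section 3 we state the main theorem and reduce it to a statement on the spectrum and a statement on form factors. These are proved in Sections 4 and 5. The appendix establishes the underlying summation identity.

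## 2 Nested Bethe ansatz for the mixture

### 2.1 Notation

Let $N_1$ be the total number of particles and $N_2$ the number of bosons. Bethe parameters have a colour $a=1,2$, and $a^*=3-a$. We write $\bar t=\{\bar t^1,\bar t^2\}=\{\bar u,\bar v\}$ with $\#\bar t^a=N_a$. For dual vectors we write $\bar s=\{\bar u',\bar v'\}$. Put $\gamma=\varkappa/2$ and

$$k(x)=\frac{\gamma}{\pi(x^2+\gamma^2)},\qquad \vartheta(x)=\int_{-\infty}^xk,\qquad \Pi(\bar t)=\prod_{u\in\bar u,\,v\in\bar v}\bigl((u-v)^2+\gamma^2\bigr), \tag{2.1}$$

$$\mathsf C(\bar x|\bar y)=\frac{\prod_{i<j}(x_j-x_i)\prod_{i<j}(y_i-y_j)}{\prod_{i,j}(x_i-y_j)}. \tag{2.2}$$

For equal cardinalities (2.2) is the Cauchy determinant. The letters $C$ and $\delta$ denote large and small positive constants, which may change from line to line.

### 2.2 On-shell Bethe vectors

A state is described by functions $\psi_Y(x)$ on the simplex $0<x_1<\dots<x_{N_1}<L$, where $Y\subset\{1,\dots,N_1\}$ lists the places of the bosons. The operator $H$ is minus the Laplacian, with the following boundary conditions.

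- At $x_j=x_{j+1}$, a component with fermions at both places vanishes. So does the difference of two components related by exchanging a boson and a fermion at these places.
- The sum of those two components, and a component with two bosons, are annihilated there by $\partial_{j+1}-\partial_j-\varkappa$.
- The state is periodic. Moving a fermion from $0$ to $L$ produces the reordering sign $(-1)^{N_1-N_2-1}$.

The Bethe vector $\mathbb B(\bar t)$ has the components [1, 2]

$$\psi_Y=(-1)^{\sum_{y\in Y}y}\sum_P(-1)^Pe^{i\sum_j u_{Pj}x_j}\det_{v\in\bar v,\,y\in Y}\phi_v(y),\qquad \phi_v(y)=\prod_{j<y}(u_{Pj}-v+i\gamma)\prod_{j>y}(u_{Pj}-v-i\gamma). \tag{2.3}$$

The dual vector $\mathbb C(\bar s)$ is the adjoint of $\mathbb B(\bar s)$ for real $\bar s$, continued analytically.

For the combinations in the first boundary condition, the amplitudes in (2.3) are symmetric in the two momenta involved. For those in the second, they are symmetric functions times $u_{Pj}-u_{P(j+1)}+i\varkappa$. Hence both conditions hold for arbitrary $\bar t$. Comparing cyclically related orderings shows that periodicity follows from the Bethe equations

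$$e^{iLu}=\prod_{v\in\bar v}\frac{u-v+i\gamma}{u-v-i\gamma},\qquad 1=\prod_{u\in\bar u}\frac{u-v+i\gamma}{u-v-i\gamma}. \tag{2.4}$$

We call $\bar t$ *on-shell* if it is a real solution of their logarithmic form

$$\xi_a(t^a_j|\bar t)=I^a_j,\qquad \xi_a(x|\bar t)=\delta_{a1}\frac{Lx}{2\pi}+\sum_{w\in\bar t^{a^*}}\vartheta(x-w), \tag{2.5}$$

where the integers $I^a_j$ increase strictly with $j$ and $0<I^2_j<N_1$.

The Jacobian $G(\bar t)$ of (2.5) has diagonal entries $\xi_a'(w)$, and entries $-k(u-v)$ between different colours. It is positive definite. As in [19], (2.5) describes the minimum of a strictly convex coercive function, namely

$$\frac L{4\pi}\sum u^2+\sum_{u,v}\int_0^{u-v}\vartheta+N_1\sum v-\sum I^a_jt^a_j .$$

So the solution exists, is unique, and is analytic in $\varkappa$.

The zero mode $Q=\int\Psi_f^\dagger\Psi_b\,dx$ commutes with $H$, and $\{Q,Q^\dagger\}=N_1$. In terms of the determinants in (2.3), $Q^\dagger$ adds a row of ones, up to sign, and $Q$ contracts with this row. The sum $\sum_y\phi_v(y)$ telescopes and vanishes on-shell. Therefore

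$$\lim_{z\to\infty}z^{1-N_1}\mathbb B(\bar u,\{\bar v,z\})=\pm Q^\dagger\mathbb B(\bar u,\bar v),\qquad Q\,\mathbb B(\bar t)=0\quad\text{on-shell}. \tag{2.6}$$

### 2.3 Scalar products

Let $\bar t$ and $\bar s_0$ be on-shell with equal cardinalities, and write $N=N_1$. Put $\bar s=\bar s_0+\zeta$, shifting every parameter by a small real $\zeta\ne0$. Then $\bar s$ solves the Bethe equations with the twist $\kappa=e^{-i\zeta L}$.

For given orderings of $\bar u$ and $\bar u'$, put $p_j=u_j-u'_j$ and

$$\mathsf A_{vv'}=\sum_{y=1}^N\prod_{j<y}X_j\prod_{j>y}Y_j,\qquad \begin{aligned}X_j&=(u_j-v+i\gamma)(u_j'-v'-i\gamma),\\ Y_j&=(u_j-v-i\gamma)(u_j'-v'+i\gamma).\end{aligned} \tag{2.7}$$

By the Cauchy–Binet formula, $\mathbb C(\bar s)\mathbb B(\bar t)$ is the alternating sum, over both orderings, of $\det\mathsf A\int e^{i\sum p_jx_j}dx$. Since $X_j-Y_j=2i\gamma(v-v'-p_j)$, we have

$$\tilde{\mathsf A}_{vv'}:=\mathsf A_{vv'}-\frac{\prod X_j-\prod Y_j}{2i\gamma(v-v')}=\frac1{v-v'}\sum_yp_y\prod_{j<y}X_j\prod_{j>y}Y_j. \tag{2.8}$$

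The Bethe equations give $\prod X_j=\prod Y_j$, and hence $\tilde{\mathsf A}=\mathsf A$. They also show that $e^{iLp_N}\det\mathsf A$ equals $\kappa$ times the determinant with the last place moved to the front.

The integral over the simplex is a sum over its vertices. The vertex with $m$ coordinates equal to $L$ contributes

$$J^+(p_1,\dots,p_{N-m})\,J^-(p_{N-m+1},\dots,p_N)\prod_{j>N-m}e^{iLp_j},$$

where

$$J^+(p_1,\dots,p_r)=\prod_{j=1}^r\frac{i}{p_j+\dots+p_r},\qquad J^-(p_1,\dots,p_r)=\prod_{j=1}^r\frac{-i}{p_1+\dots+p_j}. \tag{2.9}$$

Moving the last $m$ places to the front, we obtain $\mathbb C(\bar s)\mathbb B(\bar t)=\mathcal S$, with

$$\mathcal S=\sum_{P,P'}(-1)^{PP'}\det\tilde{\mathsf A}\;\sum_{m=0}^N\kappa^mJ^-(p_1,\dots,p_m)J^+(p_{m+1},\dots,p_N). \tag{2.10}$$

This function is universal: it does not contain $L$, and we may treat $\bar s,\bar t,\kappa$ as free variables. To evaluate it, put $\kappa_1=\kappa$, $\kappa_2=1$ and

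$$R_a(z)=\frac{\prod_j(z-s^a_j)}{\prod_j(z-t^a_j)},\qquad U_a(z)=iR_{a^*}(z+i\gamma)-i\kappa_aR_{a^*}(z-i\gamma),\qquad K_a(x)=\frac i{x+i\gamma}-\frac{i\kappa_a}{x-i\gamma}. \tag{2.11}$$

Let $r_w$ be the residue of $R_a$ at $w\in\bar t^a$. Define a matrix $\mathcal L$, indexed by $\bar t$, whose non-zero entries are

$$\mathcal L_{ww}=U_a(w),\qquad \mathcal L_{ww'}=-K_a(w-w')\,r_{w'},\qquad w\in\bar t^a,\quad w'\in\bar t^{a^*}. \tag{2.12}$$

By partial fractions, the sum of its columns is $i(1-\kappa)\chi$, where $\chi$ is the indicator vector of $\bar u$.

**Lemma 2.1.** *For all $N_1,N_2\ge0$ and generic complex $\bar s,\bar t,\kappa$,*

$$\mathcal S=\varkappa^{-N_2}\,\Pi(\bar t)\,\mathsf C(\bar u|\bar u')\,\mathsf C(\bar v|\bar v')\det\mathcal L. \tag{2.13}$$

We prove this in Appendix A.

Write $\sigma_a[\varphi]=\sum_j\varphi(t^a_j)-\sum_j\varphi(s^a_j)$. Since $\arg(x+i\gamma)=\pi(1-\vartheta(x))$, for arbitrary cardinalities we have

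$$U_a(x)=\pm2\kappa_a^{1/2}\,e^{-\frac12\sigma_{a^*}[\log((x-\cdot)^2+\gamma^2)]}\,\sin\pi\bigl(\xi_a(x|\bar t)-\xi_a(x-\zeta|\bar s_0)\bigr). \tag{2.14}$$

The sign depends only on the cardinalities.

**Proposition 2.1.** *The on-shell vectors $\mathbb B(\bar t)$ and their descendants $Q^\dagger\mathbb B(\bar t)$ form an orthogonal basis of every sector with $N_1\ge1$, and*

$$\|\mathbb B(\bar t)\|^2=\varkappa^{-N_2}\,\Pi(\bar t)\det\bigl(2\pi G(\bar t)\bigr). \tag{2.15}$$

*If $N_1-N_2$ is odd, the ground state is unique and has the quantum numbers*

$$\mathring I^a_j=j+(N_{a^*}-N_a-1)/2. \tag{2.16}$$

*Here $I^2_j=N_1$, which occurs only for one fermion, denotes a descendant.*

*Proof.* Let $\zeta\to0$ in (2.13). If $\bar s_0=\bar t$, then $\mathcal L=-2\pi\zeta G+O(\zeta^2)$, which gives (2.15). Otherwise let $m$ be the number of common roots of equal colour. The Cauchy factors are $O(\zeta^{-m})$. The column of a common root is $O(\zeta)$ by (2.14). One more column can be replaced by the sum of all columns, which is also $O(\zeta)$. Thus the scalar product vanishes. Orthogonality for descendants follows from (2.6).

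For completeness we use continuity in $\varkappa$, as Dorlas did for bosons [20]. Put $S=\{I^2_j\}$, adding $N_1$ to $S$ for a descendant, and set

$$n_j=I^1_j-\#\{i\in S:i<j\}.$$

This sequence is non-decreasing, and $n_j=n_{j+1}$ is possible only for $j\in S$. As $\varkappa\to0$ we have $u_j\to2\pi n_j/L$. Indeed, these values, with $v_i$ placed between $u_{I^2_i}$ and $u_{I^2_i+1}$, minimize the limiting convex function, which is strictly convex in $\bar u$.

Assign $n_j$ to a boson if $j\in S$ and to a fermion otherwise. This is a bijection between our labels and the Fock basis of the free gas.

The operators $H$ form a self-adjoint holomorphic family of type (B) with compact resolvent. Their spectrum therefore consists of branches analytic in $\varkappa\in\mathbb R$ [21, Ch. VII]. By orthogonality and analyticity, our labels inject into the set of branches. At $\varkappa=0$ they exhaust every eigenvalue with its multiplicity, so the injection is onto.

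For odd $N_1-N_2$ the boundary conditions contain no minus signs, and the configuration space is connected. By the Perron–Frobenius theorem the lowest eigenvalue is simple for all $\varkappa\ge0$. It is therefore a single branch, and at $\varkappa=0$ its label is (2.16). ∎

### 2.4 Zero modes and form factors

A field lowers $(N_1,N_2)$ by $d$, where $d=(1,0)$ for $\Psi_f$ and $d=(1,1)$ for $\Psi_b$. We keep the definitions (2.11) and (2.12) when $\#\bar s^a=N_a-d_a$. Then $\sum_{u\in\bar u}r_u=1$.

**Proposition 2.2.** *Let $\bar t$ and $\bar s_0$ be on-shell, and let $\bar s=\bar s_0+\zeta$ with generic $\zeta\in\mathbb C$. For either field,*

$$\mathbb C(\bar s)\Psi(0)\mathbb B(\bar t)=\pm\varkappa^{-N_2}\,\Pi(\bar t)\,\mathsf C(\bar u|\bar u')\,\mathsf C(\bar v|\bar v')\,\det_{w,w'}\bigl(U(w)\delta_{ww'}-\mathcal M(w,w')r_{w'}\bigr). \tag{2.17}$$

*Here $U(w)=U_a(w)$ for $w\in\bar t^a$. The kernel $\mathcal M$ equals $K_a(w-w')$ for different colours, the constant $i(1-\kappa)(1-d_2)-1$ on $\bar u\times\bar u$, and zero on $\bar v\times\bar v$. The sign depends only on the cardinalities.*

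*Proof.* By analyticity we may take $\zeta$ small, real and non-zero.

For $\Psi_f$, add to $\bar u'$ a parameter $w\to+\infty$ with $e^{-iLw}=\kappa$. By (2.3), the dual vector becomes

$$\pm w^{N_2}\,\mathbb C(\bar s)\int_0^Le^{-iwx}\Psi_f(x)\,dx$$

plus terms with lower powers of $w$, each containing an oscillating factor $e^{-iwx_j}$. Integration by parts gives, for the scalar product with $\mathbb B(\bar t)$,

$$\pm i(1-\kappa)\,w^{N_2-1}\,\mathbb C(\bar s)\Psi_f(0)\mathbb B(\bar t)+O(w^{N_2-2}).$$

The enlarged set solves the twisted Bethe equations with relative error $O(1/w)$. In the derivation of (2.10), every entry of $\mathsf A$ is now $O(w)$ and every product $J^-J^+$ is $O(1/w)$. Each use of the Bethe equations changes an entry by $O(1)$. Hence the scalar product equals $\mathcal S+O(w^{N_2-2})$.

In (2.13), the first Cauchy factor acquires $\pm w^{-1}$ and each $v$-row of $\mathcal L$ acquires $-w$. We obtain (2.17) with its determinant replaced by $\mathcal T$, the determinant of $\mathcal L$ with one column replaced by $\chi$.

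For $\Psi_b$, add also a parameter $z$ to $\bar v'$, and let $z\to\infty$ after $w\to\infty$. The relative error in the Bethe equations is $O(1/z)$, and the new column of $\mathsf A$ is $O(wz^{N_1-2})$. So the formula just obtained holds up to $O(z^{N_1-3})$. By (2.6) and $\{Q,\Psi_f\}=\Psi_b$, the leading term of its left side is $\pm z^{N_1-2}\,\mathbb C(\bar s)\Psi_b(0)\mathbb B(\bar t)$. On the right, the second Cauchy factor acquires $\pm z^{-1}$ and $\mathcal T$ acquires $(-z)^{N_1-1}$.

Finally, the columns of the matrix in (2.17) sum to $\chi$, and they differ from those of $\mathcal L$ by multiples of $\chi$. Its determinant is therefore $\mathcal T$. ∎

### 2.5 Dressed quantities

For $q_1,q_2>0$, define an operator on pairs of functions by

$$(\hat KF)_a(x)=\int_{-q_{a^*}}^{q_{a^*}}k(x-y)F_{a^*}(y)\,dy .$$

It is symmetric, preserves positivity and has norm less than one. The densities, dressed energies and dressed charges are defined by

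$$(1-\hat K)\rho=\bigl(\tfrac1{2\pi},0\bigr),\qquad (1-\hat K)\varepsilon=(x^2-h_1,\,-h_2),\qquad \bigl((1-\hat K)Z^{a'}\bigr)_a=\delta_{aa'}. \tag{2.18}$$

The chemical potentials $h_a$ are fixed by $\varepsilon_a(\pm q_a)=0$. To construct them, solve $(1-\hat K)\varepsilon'=(2x,0)$ and integrate from $q_a$. The operator $\hat K$ preserves odd functions that are positive for $x>0$. Hence $\varepsilon_a'(x)>0$ for $x>0$, and $h_2=(\hat K\varepsilon)_2(q_2)<0$. Put

$$D_a=\int_{-q_a}^{q_a}\rho_a,\qquad \mathsf v_a=\frac{\varepsilon_a'(q_a)}{2\pi\rho_a(q_a)},\qquad Z_{aa'}=Z^{a'}_a(q_a).$$

Every pair of densities $0<D_2<D_1$ occurs. Indeed, $D_1\ge q_1/\pi$ increases continuously with $q_1$ from $0$ to $\infty$. Along a level curve of $D_1$, the ratio $D_2/D_1$ tends to $0$ as $q_2\to0$ and to $1$ as $q_2\to\infty$.

A *charge* is a pair $\mathbf m=(d,\ell)\in\mathbb Z^2\times\mathbb Z^2$. Its shift function $F$ and its four edge exponents are defined by

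$$\bigl((1-\hat K)F\bigr)_a=\ell_a+d_{a^*}\vartheta(x-q_{a^*}),\qquad \nu_{a+}=d_a-F_a(q_a),\qquad \nu_{a-}=F_a(-q_a). \tag{2.19}$$

We write $e=(a,\pm)$ for an edge, $|\nu|^2=\sum_e\nu_e^2$, and $\mathsf j_a=\ell_a+(d_{a^*}-d_a)/2$.

The *principal charge* of $\Psi_b$ is $d=(1,1)$, $\ell=0$. The two principal charges of $\Psi_f$ are $d=(1,0)$ with $\ell=0$ or $\ell=(1,-1)$.

**Lemma 2.2.** *The matrix $Z$ is invertible, and*

$$\nu_\pm=\tfrac12(Z^{T})^{-1}d\mp Z\mathsf j. \tag{2.20}$$

*For each field, $|\nu|^2$ attains its minimum over $\ell$ exactly at the principal charges. For these charges $0<|F_a|<1$, and $F_a>0$ when $d_a=1$.*

*Proof.* Differentiating (2.19) gives

$$((1-\hat K)F')_{a^*}=\nu_{a+}k(x-q_a)+\nu_{a-}k(x+q_a).$$

Pairing with $Z^{a'}$ yields $Z^T(\nu_++\nu_-)=d$ for every $d$, so $Z$ is invertible. The even part of $F-d/2$ solves the integral equation with source $\mathsf j$. This proves (2.20).

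The components of $(1-\hat K)1$ are $\vartheta(x-q_{a^*})+\vartheta(-x-q_{a^*})$, four terms in all. If a source consists of some but not all of these terms, the solution lies strictly between $0$ and $1$. This covers the principal charges with $\ell=0$. The remaining shift function is obtained by the reflection $F_a(x)\mapsto d_a-F_a(-x)$.

The same argument applies to $Z^1-Z^2+(0,1)$. Thus $Z(1,-1)^T=(p_1,-p_2)^T$ with $0<p_a<1$. Since $Z_{aa}\ge1$,

$$\det Z=p_1Z_{22}+p_2Z_{11}-p_1p_2\ge p_1+p_2-p_1p_2>|p|^2/2 .$$

By (2.20), we must minimize $|Z\mathsf j|$. For $\Psi_b$ we have $\mathsf j\in\mathbb Z^2$, and the minimum is at $0$. For $\Psi_f$ we have $\mathsf j\in(\mathbb Z+\frac12)^2$. On the line $\mathsf j_1+\mathsf j_2=0$ the minimum is $|p|/2$, attained at the principal charges. Off this line, $|Z\mathsf j|\ge\det Z/|p|>|p|/2$. ∎

We denote the two minima by $\eta_b$ and $\eta_f$.

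## 3 Main results

From now on $\varkappa$ is fixed, $(q_1,q_2)$ stays in a compact subset of $(0,\infty)^2$, and $L\to\infty$. We assume that the numbers $N_a=LD_a$ are integers with odd difference. We write $\lambda=\log L$, and $\tilde O(X)$ means $O(\lambda^CX)$.

Let $\Omega$ be the normalized ground state with these particle numbers. Let $\mathcal H=H-h_1N_1-h_2N_2-\mathrm{const}$, where the $N_a$ act as number operators and $\mathcal H\Omega=0$. Put $\mathcal O(x,\tau)=e^{\tau\mathcal H}\mathcal O(x)e^{-\tau\mathcal H}$. The principal charges of $\Psi^\dagger$ are, by definition, the negatives of those of $\Psi$.

**Theorem 3.1.** *There are amplitudes $A_b,A_f>0$, depending only on $\varkappa,q_1,q_2$, with the following property. Fix $T>0$ and operators $\mathcal O_1,\dots,\mathcal O_n\in\{\Psi_b,\Psi_b^\dagger,\Psi_f,\Psi_f^\dagger\}$ whose product conserves both particle numbers. Then, uniformly for real $x_j$ and complex $\tau_j$ with $|\tau_j|\le TL$ and $\operatorname{Re}(\tau_j-\tau_{j+1})\ge L/\sqrt{\log L}$,*

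$$\begin{aligned}\langle\Omega|\mathcal O_1(x_1,\tau_1)\cdots\mathcal O_n(x_n,\tau_n)|\Omega\rangle={}&\sum\omega\prod_{j}A_j\,e^{-2\pi i x_j\,\mathsf j(\mathbf m_j)\cdot D}\\ &\times\prod_{i<j}\prod_{a,\pm}\Bigl(\frac L\pi\sinh\frac{\pi(\mathsf v_a\tau_{ij}\mp ix_{ij})}L\Bigr)^{\nu_{a\pm}(\mathbf m_i)\nu_{a\pm}(\mathbf m_j)}+O\bigl(L^{-\frac12\sum_j\eta_j-\delta}\bigr).\end{aligned} \tag{3.1}$$

*Here $x_{ij}=x_i-x_j$, $\tau_{ij}=\tau_i-\tau_j$, and $A_j,\eta_j$ refer to the species of $\mathcal O_j$. The sum runs over the principal charges $\mathbf m_j$ of $\mathcal O_j$ with $\sum\mathbf m_j=0$. The factors $\omega$ have modulus one and do not depend on the $x_j,\tau_j$. They equal $1$ if $n=2$ or if all the fields are bosonic.*

Powers are defined by $(2\sinh w)^p=e^{pw}(1-e^{-2w})^p$. Each term of the sum has size $L^{-\frac12\sum\eta_j}$ up to powers of $\log L$, so the remainder is smaller by a power of $L$. In particular, for $L/\sqrt{\log L}\le\tau\ll L$ and $|x|\ll L$,

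$$\langle\Psi_b^\dagger(x,\tau)\Psi_b(0,0)\rangle\sim A_b^2\prod_{a=1,2}(x^2+\mathsf v_a^2\tau^2)^{-\nu_{a+}^2}. \tag{3.2}$$

For the Fermi field with $\ell=0$, (2.20) gives $|\nu_+|^2-|\nu_-|^2=1$. Hence $\eta_f=1+2|\nu_-|^2>1$, and the fermion has an anomalous dimension at every $\varkappa>0$.

Theorem 3.1 follows from two statements. Let $|\mathbf m,\alpha\rangle$ be the normalized on-shell vector with $N_a-d_a$ roots of colour $a$ and quantum numbers

$$I^a_j=\mathring I^a_j+\ell_a+(\alpha_{a+})_{N_a-d_a+1-j}-(\alpha_{a-})_j . \tag{3.3}$$

Here $\alpha=(\alpha_e)$ consists of four partitions, of total size $|\alpha|$. Throughout, $|d_a|\le n$. We call such a state *low* if $|\ell|^2+|\alpha|\le\lambda^2$.

**Proposition 3.1.** *Put $\mathsf L_e=\frac12\nu_e(\mathbf m)^2+|\alpha_e|$. A low state has*

$$\mathcal H=\frac{2\pi}L\sum_a\mathsf v_a(\mathsf L_{a+}+\mathsf L_{a-})+\tilde O(L^{-2}),\qquad \sum_ju_j=2\pi\,\mathsf j\cdot D+\frac{2\pi}L\sum_a(\mathsf L_{a+}-\mathsf L_{a-}). \tag{3.4}$$

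*All other basis vectors of these sectors have $\mathcal H\ge\delta\lambda^2/L$.*

On symmetric functions, with power sums $\mathsf p_r$ and the orthonormal Schur basis, consider the vertex operator

$$V_\nu=\exp\Bigl(-\nu\sum_{r\ge1}\frac{\mathsf p_r}r\Bigr)\exp\Bigl(\nu\sum_{r\ge1}\frac{\partial}{\partial\mathsf p_r}\Bigr),\qquad V_\nu(\alpha,\beta)=\sum_\mu s_{\alpha/\mu}[-\nu]\,s_{\beta/\mu}[\nu]. \tag{3.5}$$

Here $[\nu]$ denotes the specialization $\mathsf p_r=\nu$. For real $\nu$, the adjoint of $V_\nu$ is $V_{-\nu}$.

**Theorem 3.2.** *Let $\mathsf F=\langle\mathbf m'+\mathbf m,\alpha|\Psi(0)|\mathbf m',\beta\rangle$ be a form factor of either field between low states. Write $\mathbf m=(d,\ell)$, $\nu=\nu(\mathbf m)$ and $\Lambda=1+|\ell|$. Then*

$$|\mathsf F|\le L^{-|\nu|^2/2}\exp\Bigl(C\Lambda^2\log^2\lambda+C\Lambda\sqrt{|\alpha|+|\beta|}\Bigr). \tag{3.6}$$

*If $\mathbf m$ is principal, then*

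$$\mathsf F=\omega A\Bigl(\frac{2\pi}L\Bigr)^{\eta/2}\prod_eV_{\nu_e}(\alpha_e,\beta_e)\,\bigl(1+\tilde O(L^{-1})\bigr). \tag{3.7}$$

*Here $A>0$ depends only on the field and on $\varkappa,q_1,q_2$. The phase $\omega$ does not depend on $\alpha,\beta$.*

*Proof of Theorem 3.1.* The Sobolev inequality for $x\mapsto\Psi(x)\psi$ gives

$$\|\Psi(0)\psi\|^2\le C\langle\psi|H+N_1|\psi\rangle\le C\langle\psi|\mathcal H+CL|\psi\rangle .$$

Thus a field, combined with a third of an adjacent evolution operator or with $\Omega$, has norm at most $L^C$. Insert the basis of Proposition 2.1 between the fields. By Proposition 3.1, the terms containing a state that is not low total $O(L^Ce^{-\delta\lambda^{3/2}})$.

A low intermediate state carries a factor of modulus at most $2e^{-\delta|\alpha|/\sqrt\lambda}$. There are at most $e^{C\sqrt p}$ choices of $\alpha$ with $|\alpha|=p$. By (3.6), a fixed sequence of charges therefore contributes at most

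$$\prod_jL^{-|\nu(\mathbf m_j)|^2/2}\,e^{C\Lambda_j^2\sqrt\lambda}.$$

By Lemma 2.2, a non-principal charge has $|\nu|^2\ge\eta+\delta\Lambda^2$. Hence all sequences containing such a charge fit, together, into the remainder of (3.1).

For the principal sequences we use (3.4) and (3.7). The same estimate shows that their errors contribute $L^{-\frac12\sum\eta_j-1+o(1)}$. The bound (5.2) below allows us to extend the sums to all partitions.

Put $w_{ij}=2\pi(\mathsf v_a\tau_{ij}\mp ix_{ij})/L$. At each edge, commuting the exponentials in (3.5) gives $\prod_{i<j}(1-e^{-w_{ij}})^{\nu_i\nu_j}$. Since $\sum\nu_j=0$, the terms $\frac12\nu^2$ in (3.4) give $\prod_{i<j}e^{\nu_i\nu_jw_{ij}/2}$. The powers of $L$ give $\prod_{i<j}(L/2\pi)^{\nu_i\nu_j}$. Together these form (3.1).

If $n=2$, or if all fields are bosonic, every step between two charges is traversed equally often in both directions. The phases then cancel. ∎

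## 4 Low-lying states

### 4.1 Bethe roots

Suppose the roots lie in a fixed compact set and $N_a\asymp L$. The off-diagonal entries of $G$ are non-positive. For small $\delta$, $G$ maps the vector equal to $1$ on $\bar u$ and $1+\delta$ on $\bar v$ to a vector with all entries at least $L/C$. Hence $\|G^{-1}\|_{\infty}\le C/L$.

Now move the quantum numbers along a straight line. It follows that a configuration solving (2.5) with errors at most $\epsilon=o(L)$ is within $C\epsilon/L$ of the true solution.

Let $\xi^0_a(x)=D_{a^*}/2+\int_0^x\rho_a$. We claim that a low state with shift function $F$ satisfies

$$\sum_j\varphi(t^a_j)=L\int_{-q_a}^{q_a}\varphi\rho_a-d_a\varphi(q_a)+\int_{-q_a}^{q_a}\varphi'F_a+\tilde O(L^{-1}),\qquad \xi_a=L\xi^0_a+\ell_a-F_a+\tilde O(L^{-1}). \tag{4.1}$$

The first estimate is uniform for $\varphi$ bounded in $C^2$ near $[-q_a,q_a]$. The second holds in a fixed complex neighbourhood of that interval.

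To see this, define trial points $w_j$ by

$$L\xi_a^0(w^0_j)=\mathring I^a_j,\qquad L\xi^0_a(w_j)=I^a_j-\ell_a+F_a(w^0_j).$$

For them, the first formula of (4.1) follows from the midpoint rule and Taylor's formula; the partitions contribute $O(|\alpha|/L)$. Taking $\varphi=\vartheta(x-\cdot)$ and using (2.19) gives the second formula. So the trial points solve (2.5) up to $\tilde O(L^{-1})$. The true roots differ from them by $\tilde O(L^{-2})$, which proves the claim.

### 4.2 Proof of Proposition 3.1

Summing (2.5) over all roots gives

$$\frac L{2\pi}\sum_ju_j=\sum_a\bigl(\mathsf j_a(N_a-d_a)+|\alpha_{a+}|-|\alpha_{a-}|\bigr).$$

By (2.20), $|\nu_+|^2-|\nu_-|^2=-2d\cdot\mathsf j$. This proves the momentum formula.

For any on-shell state, (2.18) gives the exact identity

$$\mathcal H=\sum_a\Bigl(\sum_j\varepsilon_a(t^a_j)-\int_{-q_a}^{q_a}\varepsilon_a\,d\xi_a\Bigr)+c_L, \tag{4.2}$$

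with $c_L$ independent of the state.

Consider a low state and its block of quantum numbers before the partitions are added. By (4.1), the half-integer ends of this block lie at distances $|\nu_{a\pm}|+\tilde O(L^{-1})$ from $\xi_a(\pm q_a)$. Near these points $\varepsilon_a\circ\xi_a^{-1}$ has slope $\pm2\pi\mathsf v_a/L+\tilde O(L^{-2})$. The Euler–Maclaurin formula turns the sum in (4.2) into

$$\frac{2\pi}L\sum_{a,\pm}\mathsf v_a\Bigl(\mathsf L_{a\pm}-\frac1{24}\Bigr)+\tilde O(L^{-2}).$$

Comparing with $\Omega$ proves (3.4), and shows that $c_L=O(1/L)$.

Now take any on-shell state with $\mathcal H\le E/L$, where $E=\delta\lambda^2$. Then $\sum u_j^2\le CL$, so at least half of the $u_j$ are bounded. Hence $\xi'_a\asymp L$ and $\xi_a''=O(L)$ on compact sets, for both colours.

Because $\varepsilon_a(\pm q_a)=0$, the integral in (4.2) equals, up to $O(1/L)$, the sum of $\varepsilon_a$ over the points of $[-q_a,q_a]$ where $\xi_a\in\mathbb Z$. Call the unoccupied such points *holes*, and call the roots outside $[-q_a,q_a]$ *particles*. Then

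$$\mathcal H=\sum_{\text{particles and holes}}|\varepsilon_a|+O(1/L).$$

We have $|\varepsilon_a(x)|\ge C^{-1}\min(1,||x|-q_a|)$. So the quantum numbers of the particles and holes lie at total distance $O(E)$ from the points $\xi_a(\pm q_a)$. Being distinct integers, they number $O(\sqrt E)$.

Substituting this into (2.5) gives $(1-\hat K)\xi'=(L/2\pi,0)+O(\sqrt E)$, and then $\xi=L\xi^0+O(\sqrt E)$. Packing the quantum numbers at each edge into a block takes $O(E)$ unit steps. The state thus has the form (3.3) with $|\ell|^2+|\alpha|\le CE$. It is low if $\delta$ is small.

Finally, applying $Q^\dagger$ raises $\mathcal H$ by $-h_2>0$. So the descendants also satisfy the lower bound. ∎

## 5 Form factors between low-lying states

### 5.1 Identities for the vertex operator

Let $c$ and $h$ denote the content and hook length of a box. Weyl's formula for the $GL(m)$ module with highest weight $(\alpha_1,\alpha_2,\dots,-\beta_2,-\beta_1)$ reads

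$$\dim_m(\alpha,\beta)=\prod_{\square\in\alpha}\frac{m+c}h\prod_{\square'\in\beta}\frac{m+c'}{h'}\prod_{\square,\square'}\Bigl(1-\frac1{(m+c+c')^2}\Bigr).$$

Koike's formula [22] states that this dimension equals $\sum_\mu(-1)^{|\mu|}s_{\alpha/\mu}[m]\,s_{\beta/\mu^T}[m]$. Hence $V_{-m}(\alpha,\beta)=(-1)^{|\beta|}\dim_m(\alpha,\beta^T)$ for all large $m$. Both sides are rational in $m$, so

$$V_\nu(\alpha,\beta)=\prod_{\square\in\alpha}\frac{c-\nu}h\prod_{\square'\in\beta}\frac{c'+\nu}{h'}\prod_{\square,\square'}\Bigl(1-\frac1{(c-c'-\nu)^2}\Bigr). \tag{5.1}$$

We also have, by [23, I.5, Ex. 28],

$$\sum_{\alpha,\mu}x^{|\alpha|}\,|s_{\alpha/\mu}[\nu]|^2=\prod_{r\ge1}(1-x^r)^{-1-|\nu|^2}.$$

Optimizing in $x$ and applying the Cauchy–Schwarz inequality to (3.5) gives, for complex $\nu$,

$$|V_\nu(\alpha,\beta)|\le\exp\bigl(C(1+|\nu|)\sqrt{|\alpha|+|\beta|}\bigr). \tag{5.2}$$

### 5.2 Factorization

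Let $\bar t$ and $\bar s_0$ be the roots of the two states in Theorem 3.2. In this section $N_a=\#\bar t^a$. The function

$$\mathsf F(\zeta)=\kappa^{-N_1/2}\,\frac{\mathbb C(\bar s_0+\zeta)\Psi(0)\mathbb B(\bar t)}{\|\mathbb B(\bar s_0)\|\,\|\mathbb B(\bar t)\|}$$

is entire, and $\mathsf F(0)=\mathsf F$. We treat two cases together.

- **(P)** The charge $\mathbf m$ is principal and $\zeta=0$. We put $\epsilon=1$.
- **(C)** The charge is arbitrary, $|\zeta|L=1/\lambda$, and $\epsilon:=L|\operatorname{Im}\zeta|\ge L^{-2/3}$.

We call a factor *tame* if it has the following two properties. In case (P), it equals a non-zero constant, depending only on $\varkappa,q_1,q_2,\mathbf m$, times $1+\tilde O(L^{-1})$. In case (C), its modulus is at most

$$\exp\bigl(C\Lambda^2\log^2(\lambda/\epsilon)+\tilde O(L^{-1}\epsilon^{-2})\bigr).$$

Put $F^\zeta=F+\zeta L\rho$, and let $\nu_e(\zeta)$ be its edge exponents as in (2.19). We shall prove

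$$\mathsf F(\zeta)=\pm(\text{tame})\cdot L^{-\frac12\sum_e\nu_e(\zeta)^2}\prod_eV_{\nu_e(\zeta)}(\alpha_e,\beta_e), \tag{5.3}$$

with a sign independent of the partitions.

Write $\xi^t_a=\xi_a(x|\bar t)$ and $\xi^s_a=\xi_a(x-\zeta|\bar s_0)$. By (4.1),

$$\hat F_a:=\ell_a+\xi^t_a-\xi^s_a=F^\zeta_a+\tilde O(L^{-1}),\qquad \sigma_a[\varphi]=d_a\varphi(q_a)-\int_{-q_a}^{q_a}\varphi'F^\zeta_a+\tilde O(L^{-1}). \tag{5.4}$$

In both cases, $\hat F_a$ stays at distance at least $\delta\epsilon$ from $\mathbb Z$ on $[-q_a,q_a]$. In case (P) this is Lemma 2.2. In case (C), $\operatorname{Im}\hat F_a$ has a fixed sign and size $\asymp\epsilon$.

Substituting (2.14) and (2.15) into (2.17), we find

$$\mathsf F(\zeta)=\pm\sqrt{\frac{(2\pi)^{d_1+d_2}}{\varkappa^{d_2}\,\mathcal G_t\mathcal G_s}}\;e^{-\frac12\sigma_1\otimes\sigma_2[\log((x-y)^2+\gamma^2)]}\;\mathcal D\,\mathcal C_1\mathcal C_2. \tag{5.5}$$

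Here $\mathcal G=\det G/\prod_w\xi'(w)$, and

$$\mathcal D=\det\Bigl(\delta_{ww'}-\frac{\mathcal M(w,w')r_{w'}}{U(w)}\Bigr),\qquad \mathcal C_a=\prod_{w\in\bar t^a}\frac{\sin\pi\hat F_a(w)}\pi\cdot\frac{\mathsf C(\bar t^a|\bar s^a)}{\prod_{\bar t^a}\sqrt{(\xi^t_a)'}\,\prod_{\bar s^a}\sqrt{(\xi^s_a)'}} .$$

The exponential in (5.5) is tame by (5.4). The Fredholm series for $\mathcal G$ consists of Riemann sums. With Hadamard's inequality, this gives $\mathcal G=\det(1-\hat K)+\tilde O(L^{-1})$, and $\det(1-\hat K)>0$. It remains to treat $\mathcal D$ and $\mathcal C_a$.

### 5.3 The determinant $\mathcal D$

Expand $\mathcal D$ in principal minors. Write each sum over roots as a sum of residues:

$$\mathcal D=\sum_{m\ge0}\frac{(-1)^m}{m!}\sum_{a_1,\dots,a_m}\oint\det_{i,j\le m}\mathcal M(z_i,z_j)\prod_{i=1}^m\frac{R_{a_i}(z_i)}{U_{a_i}(z_i)}\frac{dz_i}{2\pi i}. \tag{5.6}$$

The contours surround $[-q_a,q_a]$ at distance $\varrho=\delta\epsilon/\Lambda$, so they enclose all roots. Since $\hat F'=O(\Lambda)$, we have $|\sin\pi\hat F|\ge\delta\epsilon$ on and inside them. Thus $|U_a|\ge\epsilon e^{-C\Lambda}$ there.

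The distance $|s_j-t_j|$ is $O(\Lambda/L)$, apart from displacements totalling $\tilde O(L^{-1})$. Pairing $s_j$ with $t_j$ gives $|R_a|\le\varrho^{-C\Lambda}$ on the contours.

The kernel $\mathcal M$ is analytic in fixed neighbourhoods of the intervals. Its Chebyshev expansion has the form $\sum_pf_p(z)g_p(z')$, with $|f_p|\le e^{-\delta p}$ and $|g_p|\le C$ on the contours. By Cauchy–Binet and Hadamard, its $m\times m$ minors are at most $(Cm)^me^{-\delta m^2}$. Therefore

$$|\mathcal D|\le\sum_m(\lambda/\epsilon)^{C\Lambda m}e^{-\delta m^2}\le\exp\bigl(C\Lambda^2\log^2(\lambda/\epsilon)\bigr).$$

In case (P) the contours are fixed, and (5.4) and (5.6) give $\mathcal D=\mathcal D_\infty+\tilde O(L^{-1})$. To show that $\mathcal D_\infty\ne0$, we may take empty partitions.

By Lemma 2.2, the sets $\bar s^a$ and $\bar t^a$ then interlace. So the residues $r_w$ of one colour all have the same sign, and $r_u>0$. Since $\kappa=1$, we have $U_a(w)=\sum_{w'}K_a(w-w')r_{w'}$. The matrices

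$$P_a(w,w')=K_a(w-w')\,r_{w'}/U_a(w)$$

are therefore stochastic. They are mutually adjoint with respect to the weights $|r_wU(w)|$.

The product $P=P_1P_2$ thus has non-negative spectrum, and $\delta r_{u'}\le P(u,u')\le r_{u'}/\delta$. Its eigenvalue $1$ is simple. Its other eigenvalues $\mu_i$ lie in $[0,1-\delta]$ and sum to at most $1/\delta$. Eliminating the $v$-block gives

$$|\mathcal D|=\Bigl|\det_{u,u'}\Bigl(1-P+\frac{r_{u'}}{U_1(u)}\Bigr)\Bigr|=\frac{\prod_i(1-\mu_i)}{|\sum_ur_uU_1(u)|}\ge C^{-1}e^{-1/\delta^2}.$$

Hence $\mathcal D$ is tame.

### 5.4 The Cauchy factors

We drop the colour index, put $N'=N-d$, and write $\nu_\pm$ for $\nu_\pm(\zeta)$. Use $y=\xi^t(x)+\mathrm{const}$ as a coordinate. Put $f(y)=\hat F(x)$, and define $g$ by $g(p)=f(p+g(p))$. With a suitable constant, the roots $\bar t$ and $\bar s$ become

$$i_j=j+(\beta_+)_{N+1-j}-(\beta_-)_j,\qquad y_j=p_j+g(p_j),\qquad p_j=j+(\alpha_+)_{N'+1-j}-(\alpha_-)_j .$$

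By (5.4), $g$ is a smooth function of $p/N$ with $C^3$ norm $O(\Lambda)$. Up to $\tilde O(L^{-1})$ it is determined by $F^\zeta$, and its end values are $\nu_-$ and $d-\nu_+$.

**Change of variables.** The second fraction in $\mathcal C$ equals

$$L^{-d^2/2}\,\mathsf C(\bar\imath|\bar y)\,\exp\Bigl(\tfrac12\sigma\otimes\sigma\Bigl[\log\frac{L(x-x')}{\xi^t(x)-\xi^t(x')}\Bigr]\Bigr)\prod_{\bar s}\Bigl(1+\frac{\hat F'}{(\xi^s)'}\Bigr)^{1/2}.$$

The last two factors are tame by (5.4). Put $g_j=g(j)$. Since $g_j=f(j)+f(j)f'(j)+\tilde O(L^{-2})$,

$$\prod_{j=1}^N\frac{\sin\pi f(i_j)}{\sin\pi g_j}=\exp\Bigl(-\int_{F^\zeta(-q)}^{F^\zeta(q)}\pi z\cot\pi z\,dz+\tilde O(L^{-1}\epsilon^{-2})\Bigr).$$

The integral can be taken along a segment and is $O(\Lambda^2\log(2/\epsilon))$. So this factor is tame as well. We are left with

$$\mathcal C'=\mathsf C(\bar\imath|\bar y)\prod_{j\le N}\frac{\sin\pi g_j}{\pi}.$$

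**Empty partitions.** Put $\hat\jmath=N+1-j$. The reflection formula for $\Gamma$ gives

$$\mathcal C'=\pm\Bigl(\frac{\sin\pi g_N}\pi\Bigr)^d\prod_{j\le N'}\frac{\Gamma(j)\Gamma(\hat\jmath)}{\Gamma(j+g_j)\Gamma(\hat\jmath-g_j)}\prod_{i<j\le N'}\Bigl(1+\frac{g_j-g_i}{j-i}\Bigr).$$

With $\psi=\Gamma'/\Gamma$, write

$$\log\frac{\Gamma(j+g)}{\Gamma(j)}=g\psi(j)+\frac{g^2}{2j}+\mathsf e(j,g).$$

Then $\mathsf e=O(\Lambda^3/j^2)$ for $j\ge C\Lambda$. We also have $\sum_{i<j}\frac{g_j-g_i}{j-i}=\sum_jg_j(\psi(j)-\psi(\hat\jmath-d))$. The logarithm of the two products is therefore

$$\sum_{j\le N'}\Bigl(\frac{d\,g_j}{\hat\jmath-d}-\frac{g_j^2}{2j}-\frac{g_j^2}{2\hat\jmath}\Bigr)-\sum_{j\le N'}\bigl(\mathsf e(j,g_j)+\mathsf e(\hat\jmath,-g_j)\bigr)-\frac12\sum_{i<j}\Bigl(\frac{g_j-g_i}{j-i}\Bigr)^2+\tilde O(L^{-1}).$$

The first sum is $\frac12(d^2-\nu_+^2-\nu_-^2)\log L$, plus constants and Riemann sums of size $O(\Lambda^2)$. The last sum is also a Riemann sum of size $O(\Lambda^2)$.

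In case (P) the middle sum converges with error $\tilde O(L^{-1})$, because $\partial_g\mathsf e=O(j^{-2})$. In case (C) its $O(\Lambda)$ terms near the ends are controlled by the bound $1/|\Gamma(z)|\le(2\Lambda)^{C\Lambda}$ for $z=O(\Lambda)$. Thus

$$\mathcal C'=\pm(\text{tame})\cdot L^{(d^2-\nu_+^2-\nu_-^2)/2}.$$

**Adding the partitions.** We add one box at a time. There are at most $2\lambda^2$ boxes, and each relation below holds up to a factor $1+\tilde O(L^{-1}\epsilon^{-1})$.

A unit step of one $p_j$ changes each of the $N'-1$ ratios $(y_j-y_i)/(p_j-p_i)$ by $\tilde O(L^{-2})$. So the two Vandermonde products are multiplied by Weyl dimensions, which give $N/h$ for every box.

For the denominator of $\mathsf C$, first keep $\bar\imath=\{1,\dots,N\}$. A box of $\alpha_+$ with content $c$ moves a point from $y=N+c-\nu_+$ to $y+1$, up to $\tilde O(L^{-1})$. The product over $\bar\imath$ telescopes and gives

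$$\frac{y-N}{y}\simeq\frac{c-\nu_+}N .$$

The error is controlled by $\sum_i|y-i|^{-1}\le C(\lambda+1/\epsilon)$.

Next keep $y_j=j+g_j$. A box of $\beta_+$ moves $i=N+c'$ to $i+1$. Pairing $i+1-y_{j+1}$ with $i-y_j$ gives

$$\frac{i-y_{N'}}{i+1-y_1}\simeq\frac{c'+\nu_+}N .$$

When both kinds of move are made, each pair of boxes contributes the extra factor $1-(i-y)^{-2}$, where $i-y\simeq c'-c+\nu_+$. The left edge gives the same expressions with $\nu_-$. A pair of boxes at opposite edges contributes $1+O(L^{-2})$.

By (5.1), the total factor is $V_{\nu_+}(\alpha_+,\beta_+)V_{\nu_-}(\alpha_-,\beta_-)$. This proves (5.3).

### 5.5 Proof of Theorem 3.2

In case (P), (5.3) is (3.7). The two principal charges of $\Psi_f$ have the same amplitude by the reflection $x\to-x$.

For (3.6) we use subharmonicity: $\log|\mathsf F(0)|$ is at most the mean of $\log|\mathsf F(\zeta)|$ over the circle $|\zeta|L=1/\lambda$. This argument also covers states for which $\hat F$ takes integer values, or which have common roots.

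The shift by $\zeta$ multiplies the dual wave function by $e^{-i\zeta\sum x_j}$. Also, $\|\Psi(0)\psi\|^2\le N_1/L$ for a normalized state of definite momentum. Hence $|\mathsf F(\zeta)|\le Ce^{CL\epsilon}$ on the whole circle, where $\epsilon=L|\operatorname{Im}\zeta|$. The arcs with $\epsilon<L^{-2/3}$ have relative length $\tilde O(L^{-2/3})$. They contribute at most $\tilde O(L^{-1/3})$ to the mean.

On the rest of the circle we use (5.3) and (5.2). There

$$\lambda\sum_e\nu_e(\zeta)^2=\lambda|\nu|^2+O(\Lambda).$$

The mean of $\log^2(\lambda/\epsilon)$ is $O(\log^2\lambda)$. The mean of $L^{-1}\epsilon^{-2}$ over these arcs is $\tilde O(L^{-1/3})$. This gives (3.6). ∎

## Conclusion

We have proved that the fields of the Bose–Fermi mixture converge, in all time-separated correlation functions on the ring, to vertex operators of two free bosons. The dressed charge formula (2.20) therefore gives the true critical exponents, at all couplings and densities.

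Theorem 3.1 does not cover equal times, or the limit $L\to\infty$ at fixed separation. We have not computed the constant phases $\omega$ for general fermionic correlators. The argument uses the fact that real Bethe roots describe the whole spectrum. An extension to the Gaudin–Yang or Hubbard model would require an analogue of Proposition 3.1 in the presence of complex roots.

## A Proof of Lemma 2.1

Write $N=N_1$ and $M=N_2$. Replace $\bar s$ by $\bar s+z$, and regard both sides of (2.13) as rational functions of $z$. We show by induction on $N+M$ that they have the same poles and residues, and that both vanish at infinity. For $N=0$, both sides equal $\delta_{M0}$.

**Poles.** On the right, $\mathcal L$ is polynomial in $\bar s$. So there are only simple poles, at $u=u'$ and $v=v'$. We must show that the other denominators in (2.10) cancel.

Consider the half-line sums

$$\mathcal Z^\pm_N=\sum_{P,P'}(-1)^{PP'}\det\mathsf A\;J^\pm(p_1,\dots,p_N).$$

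Splitting the places into two groups gives

$$\mathsf A=\mathsf A^{(1,\dots,m)}\prod_{j>m}Y_j+\mathsf A^{(m+1,\dots,N)}\prod_{j\le m}X_j. \tag{A.1}$$

Each $X_j$ and $Y_j$ is a row factor times a column factor, and $\tilde{\mathsf A}-\mathsf A$ does not depend on the orderings. Expand $\det\tilde{\mathsf A}$ in minors. Then $\mathcal S$ becomes a combination of products $\mathcal Z^-_m\mathcal Z^+_{N-m}$ in disjoint sets of variables, with coefficients polynomial in $\bar u,\bar u'$.

It suffices to show that $\mathcal Z^\pm_N\prod(u_i-u'_j)$ is a polynomial. This is clear for $N\le1$. For $\operatorname{Im}u_j>0$ and real $\bar s$, $\mathcal Z^+_N$ is the integral of the product of two Bethe functions over $0<x_1<\dots<x_N$.

Integration by parts and Green's formula express both

$$\Bigl(\sum u-\sum u'\Bigr)\mathcal Z^+_N\qquad\text{and}\qquad\Bigl(\sum u^2-\sum u'^2\Bigr)\mathcal Z^+_N$$

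as integrals over the face $x_1=0$. The faces $x_j=x_{j+1}$ do not contribute, by the boundary conditions. By (A.1) with $m=1$, these integrals are polynomial combinations of the functions $\mathcal Z^+_{N-1}$. The two multipliers are coprime for $N\ge2$, so the claim follows by induction. The case of $\mathcal Z^-$ is the same.

**Residues.** Let $u_N,u'_N\to w$. A term of (2.10) is singular only if this pair occupies the last place, in $J^+$, or the first place, in $J^-$. By the second form of (2.8), the entries of $\tilde{\mathsf A}$ then reduce to those for the smaller sets, multiplied by $Y$ or by $X$ respectively. Thus the coefficient of $(u_N-u'_N)^{-1}$ is the smaller $\mathcal S$ times

$$i\prod_v(w-v-i\gamma)\prod_{v'}(w-v'+i\gamma)-i\kappa\prod_v(w-v+i\gamma)\prod_{v'}(w-v'-i\gamma)=U_1(w)\prod_v\bigl((w-v)^2+\gamma^2\bigr).$$

For $v_M,v'_M\to w$, only one entry of $\tilde{\mathsf A}$ is singular. By the first form of (2.8), the corresponding factor is

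$$\varkappa^{-1}U_2(w)\prod_u\bigl((u-w)^2+\gamma^2\bigr).$$

On the right of (2.13), $r_w=0$ in either case. The column of $w$ reduces to its diagonal entry $U_a(w)$, and the complementary block is the matrix $\mathcal L$ of the smaller sets. With the factors lost from $\varkappa^{-M}\Pi$, this gives the same two recursions. For generic parameters the poles in $z$ are distinct, so by induction the residues agree.

**Behaviour at infinity.** Let $N\ge1$. The entries of $\tilde{\mathsf A}$ remain bounded, so $\mathcal S=O(z^{-N})$.

On the right, the Cauchy factors are $O(z^{-N^2-M^2})$. The $u$-rows of $\mathcal L$ are $O(z^M)$, and the $v$-rows are $O(z^N)$. Replacing one column by the sum $i(1-\kappa)\chi$ of all columns shows that $\det\mathcal L=O(z^{2NM-M})$. The right side is therefore $O(z^{-(N-M)^2-M})$, which tends to zero.

Liouville's theorem completes the proof. ∎
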